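\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Freiman--Ruzsa inverse theorems for transcendental dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
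We describe the finite sets $A\subset\bbr$ with $\abs{A+\xi\cdot A}\leq K\abs{A}$, where $\xi$ is transcendental. Such a set is covered by $e^s$ translates of a $\bbz[\xi]$-progression of rank at most $s$ and size at most $e^s\abs{A}$, with $s=O((\log K)^{4/3})$. This bound is best possible, so the analogue of the polynomial Freiman--Ruzsa conjecture is false over $\bbz[\xi]$. If Bohr conditions may be imposed on the progression then $s=O(\log K\log\log K)$ suffices.

We prove the same for every polynomial ring over $\bbz$ or $\bbf_p$ of Krull dimension $m\geq 2$, where the optimal exponent is $2m/(2m-1)$. The method also proves a conjecture of Bloom on the sizes of $A+A$ and $A+\xi\cdot A$.
\end{abstract}

An inverse theorem explains a small sumset by comparing the set with a model whose sumset is small for a visible reason. For the hypothesis $\abs{A+A}\leq K\abs{A}$ in $\bbz$ the models are convex progressions, and Raghavan \cite{Ra} has shown that the comparison need only lose a factor of $K^{O(\log\log K)}$. For the hypothesis $\abs{A+t\cdot A}\leq K\abs{A}$ in $\bbf_p[t]$, Bloom \cite{Bl} obtained polynomial bounds, building on the work of Gowers, Green, Manners, and Tao \cite{GGMT1,GGMT2}.

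Both $\bbz$ and $\bbf_p[t]$ have Krull dimension one. This paper treats the polynomial rings of higher dimension. The most familiar case is $\bbz[t]$, which governs the sum $A+\xi\cdot A$ for a transcendental real number $\xi$. Lower bounds for the size of this sum have been studied at length \cite{KL,Sa08,Sa12,CL1}, and Conlon and Lim \cite{CL2} have proved a version of Freiman's theorem for algebraic dilates, but we are not aware of an earlier inverse theorem for transcendental dilates. Freiman's theorem does apply to such an $A$, but its conclusion says nothing about how $\xi$ acts.

Throughout, $m\geq 2$ is fixed and
\[R=\bbf_p[t_1,\ldots,t_m]\qquad\text{or}\qquad R=\bbz[t_1,\ldots,t_{m-1}].\]
In the second case we put $t_m=2$, which lets us treat the two cases together. Our sets lie in a vector space $M$ over the fraction field of $R$, for example any field containing $R$.\footnote{Implicit constants in $O(\cdot)$ and $\ll$ may depend on $R$, but not on $M$. We write $\lambda\cdot A$ for a dilate, $NA$ for an $N$-fold sumset, and $\norm{\theta}$ for the distance from $\theta$ to the nearest integer. The set $A$ is always non-empty.}

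\begin{question}
What does a finite set $A\subset M$ look like if
\begin{equation}\label{eq-hyp}
\abs{A+t_i\cdot A}\leq K\abs{A}\qquad\text{for }1\leq i\leq m\,?
\end{equation}
\end{question}

The basic examples are defined by their digits. For a finite set $E\subset\bbz_{\geq0}^m$, let $[E]$ be the set of all sums $\sum_{\alpha\in E}\epsilon_\alpha t^\alpha$, where $\epsilon_\alpha\in\bbf_p$ in characteristic $p$ and $\epsilon_\alpha\in\{-1,0,1\}$ in characteristic zero. Let $D(E)\subseteq[E]$ consist of the sums with every $\epsilon_\alpha\in\{0,1\}$. These $2^{\abs{E}}$ sums are distinct. We write $I_n=\{0,\ldots,n-1\}^m$ and $[n]=[I_n]$. In $\bbz[\xi]$, for instance,
\[[n]=\{c_0+c_1\xi+\cdots+c_{n-1}\xi^{n-1}: \abs{c_j}<2^n\}.\]
The set $[n]$ has size $\exp(\Theta(n^m))$ and satisfies \eqref{eq-hyp} with $\log K\ll n^{m-1}$. This suggests the following notion of rank, which for $m=1$ would be the one used in \cite{Bl}.

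\begin{definition}[Progressions]
An \emph{$R$-progression} of rank $n_1^{m-1}+\cdots+n_d^{m-1}$ is a set
\[[n_1]\cdot x_1+\cdots+[n_d]\cdot x_d\]
with $n_i\geq1$ and $x_i\in M$. We regard $\{0\}$ as a progression of rank $0$. A set $P$ \emph{$s$-controls} $A$ if $\abs{P}\leq e^s\abs{A}$ and $A$ is covered by at most $e^s$ translates of $P$.
\end{definition}

Our first result determines the correct bounds in Freiman's theorem over $R$.

\begin{theorem}\label{th-prog}
Let $K\geq2$. If $A$ satisfies \eqref{eq-hyp} then it is $s$-controlled by an $R$-progression of rank at most $s$, for some
\[s\ll(\log K)^{2m/(2m-1)}.\]
This bound is best possible, up to the implicit constant, for all large $K$.
\end{theorem}

In particular, the polynomial bounds of \cite{Bl} fail as soon as there is a second variable. The reason is that there is a second kind of example. In dimension one the geometry of numbers turns Bohr sets into progressions, but in higher dimension this cannot be done efficiently. We therefore add them to the definition.

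\begin{definition}[Bohr progressions]
A \emph{Bohr progression} of rank $\sum_i n_i^{m-1}+\sum_j w_j^{m-1}$ is the set of all sums $f_1x_1+\cdots+f_dx_d$ in which $f=(f_1,\ldots,f_d)\in[n_1]\times\cdots\times[n_d]$ and
\[\norm{\chi_j(gf)}\leq 1/10\qquad\text{for all }1\leq j\leq r\text{ and }g\in[w_j].\]
Here $n_i,w_j\geq1$, the $x_i$ lie in $M$, and the $\chi_j:R^d\to\bbr/\bbz$ are additive characters. We call $w_j$ the \emph{width} of the $j$th condition.
\end{definition}

With these models the bounds become almost polynomial, and of the same shape as those of \cite{Ra} for $\bbz$.

\begin{theorem}\label{th-bohr}
Let $K\geq16$. If $A$ satisfies \eqref{eq-hyp} then it is $s$-controlled by a Bohr progression of rank at most $s$, for some
\[s\ll\log K\log\log K.\]
\end{theorem}

Conversely, Lemma~\ref{l-cells} below shows that a set which is $s$-controlled by a Bohr progression of rank at most $s$ satisfies \eqref{eq-hyp} with $\log K\ll s$. Theorem~\ref{th-bohr} is therefore optimal apart from the factor $\log\log K$, which we have not been able to remove.

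If $A\subset\bbr$ and $\abs{A+\xi\cdot A}\leq K\abs{A}$ then $\abs{A+2\cdot A}\leq\abs{3A}\leq K^3\abs{A}$ by the Pl\"unnecke--Ruzsa inequality. The statements in the abstract are thus the case $R=\bbz[\xi]$ and $M=\bbr$ of the two theorems. In positive characteristic we can also make the size and covering bounds polynomial.

\begin{corollary}\label{cor-p}
Let $R=\bbf_p[t_1,\ldots,t_m]$ and $K\geq16$. A finite $\bbf_p$-vector space which satisfies \eqref{eq-hyp} is a Bohr progression of rank $O(\log K\log\log K)$. Any finite set $A$ which satisfies \eqref{eq-hyp} is covered by $K^{O(1)}$ translates of a Bohr progression of rank $O(\log K\log\log K)$ and size at most $\abs{A}$.
\end{corollary}

Over $\bbz$, Lovett and Regev \cite{LR} disproved the polynomial Freiman--Ruzsa conjecture for generalised arithmetic progressions, and the accepted repair is to allow convex progressions. One might hope for a similar repair here which avoids characters. We rule out two candidates.

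The first is modelled on the Bourgain systems of Green and Sanders \cite{GS}. Call a finite symmetric set $P$ \emph{$s$-regular} if $\abs{P+P}\leq e^s\abs{P}$ and, for every $j\geq1$, there is $P_j\subseteq P$ such that
\[\abs{P_j}\geq e^{-js}\abs{P}\qquad\text{and}\qquad t^\alpha\cdot P_j\subseteq P\quad\text{for all }\alpha\in I_j.\]
Convex progressions over $\bbz$ have the corresponding property, as one sees by shrinking the convex body by a factor of $2^j$. The second candidate replaces cubes of digits by arbitrary sets $E$, charged according to their perimeter
\[\partial E=\sum_{i=1}^m\abs{(E+e_i)\setminus E}.\]

\begin{theorem}\label{th-lower}
For all large $K$ there are finite sets $A_1,A_2\subset R$ satisfying \eqref{eq-hyp} for which the following hold in any $M\supseteq R$.
\begin{enumerate}
\item If $A_1$ is $s$-controlled by an $s$-regular set then $s\gg(\log K)^{2m/(2m-1)}$.
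\item If $A_2$ is $s$-controlled by $[E_1]\cdot x_1+\cdots+[E_d]\cdot x_d$, where $\sum_i\partial E_i\leq s$, then
\[s\gg(\log K)^{2m/(2m-1)}/\log\log K.\]
\end{enumerate}
\end{theorem}

We also bound the size of $A$, with a separate constant for each dilate.

\begin{theorem}\label{th-size}
Let $K_1,\ldots,K_m\geq2$. If $A\subset M$ is finite and $\abs{A+t_i\cdot A}\leq K_i\abs{A}$ for $1\leq i\leq m$ then
\[(\log K_1)\cdots(\log K_m)\gg(\log\abs{A})^{m-1}.\]
\end{theorem}

The case $R=\bbz[\xi]$ proves Conjecture~1 of \cite{Bl}.

Theorems~\ref{th-prog}, \ref{th-bohr} and \ref{th-size} all rest on the following inequality of Pl\"unnecke type. The usual sumset calculus charges $K^{O(1)}$ for each dilate added, and so $K^{O(a^m)}$ for a cube of monomials of side $a$. After passing to a large subset we pay only $K^{O(a)}$.

\begin{proposition}\label{p-main}
There is a constant $C_0$, depending only on $R$, with the following property. Let $A\subset M$ be finite with $\abs{A+t_i\cdot A}\leq K_i\abs{A}$ and $K_i\geq2$ for all $i$. Let $a_1,\ldots,a_m\geq0$ and $N\geq1$ be integers, and put
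\[I=\prod_{i=1}^m\{0,\ldots,a_i\},\qquad\delta=\sum_{i=1}^m a_i\log K_i,\qquad\Lambda=2+N+\delta+\log\abs{A}.\]
If $a_1+\cdots+a_m\geq C_0\log\Lambda$ then there is $A'\subseteq A$ such that
\[\abs{A'}\geq e^{-O(\delta)}\abs{A}\qquad\text{and}\qquad\abs{A+NS}\leq e^{O(\delta)}\abs{A},\]
where $T=A'-A'$ and $S=\{gx:g\in[I],\ x\in T\}$.
\end{proposition}

\begin{remark}
The proof of Proposition~\ref{p-main} minimises an entropy functional and applies the fibring inequality, a strategy which comes from \cite{GMT,GGMT1}. The minimiser plays the part of the extremal subset in Petridis's proof \cite{Pe} of Pl\"unnecke's inequality. The closest earlier argument is Raghavan's \cite{Ra}, where entropy minimisation gives slow growth of iterated sums and Pinsker's inequality then gives almost periods. Our construction of progressions is a greedy packing at dyadic scales, in the manner of a Whitney decomposition. Linear versions of tiling arguments appear in the theory of amenable algebras, for example in \cite{Bar,Bac}.
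\end{remark}

We use three standard facts about finite non-empty sets; see \cite{TV}. By the Pl\"unnecke--Ruzsa inequality, $\abs{A+t_i\cdot A}\leq K\abs{A}$ implies $\abs{jA}\leq K^j\abs{A}$. By Ruzsa's covering lemma, $U\subseteq X+V-V$ for some $X\subseteq U$ with $\abs{X}\leq\abs{U+V}/\abs{V}$. Finally, by averaging,
\begin{equation}\label{eq-avg}
\max_x\,\abs{U\cap(V+x)}\geq\frac{\abs{U}\abs{V}}{\abs{U-V}}.
\end{equation}
The only place where we need an earlier inverse theorem is the corollary, which we deduce now.

\begin{proof}[Proof of Corollary~\ref{cor-p}]
In characteristic $p$ the set $[w]$ is a group, so a condition of width $w$ says that $\chi(gf)=0$ for all $g\in[w]$. Bohr progressions are therefore groups. Let $V$ be a finite vector space satisfying \eqref{eq-hyp}, and let $B$ and $s$ be given by Theorem~\ref{th-bohr}. Both $B$ and $V$ have index at most $e^{2s}$ in $B+V$. We can thus pass from $B$ to $B+V$ by adding $O(s)$ summands $[1]\cdot x=\bbf_px$, and from $B+V$ to $V$ by imposing $O(s)$ conditions of width $1$.

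For general $A$ we have $\abs{A+A}\leq K^2\abs{A}$. By the main theorem of \cite{GGMT2}, $A$ is covered by $K^{O(1)}$ cosets of a subgroup $V$ with $\abs{V}\leq\abs{A}$. Some coset contains a set $A_0\subseteq A$ of size at least $K^{-O(1)}\abs{A}$, and
\[\abs{A_0}^2/\abs{V\cap t_i\cdot V}\leq\abs{A_0+t_i\cdot A_0}\leq K\abs{A}.\]
Hence $\abs{V+t_i\cdot V}\leq K^{O(1)}\abs{V}$, and the first part applies to $V$.
\end{proof}

Proposition~\ref{p-main} is proved in Section~\ref{s-prop}, the two inverse theorems in Sections~\ref{s-prog} and \ref{s-bohr}, and the lower bounds in Section~\ref{s-lower}. Section~\ref{s-dil} derives Theorem~\ref{th-size} from Proposition~\ref{p-main} alone, so we are free to use it before then.

\section{Proof of Proposition~\ref{p-main}}\label{s-prop}

All random variables take finitely many values, and $H$ denotes Shannon entropy. A \emph{conditioned variable} is a pair $\bX=(X,W)$ of random variables with $X$ taking values in $M$, and we put $H(\bX)=H(X\mid W)$. If $\bY=(Y,V)$ is another and $c$ is a non-zero scalar then
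\[\bY+c\bX=(Y+cX,(V,W)),\]
where the two pairs are taken to be independent. This convention applies even when the same symbol is repeated. Define
\[\Phi(\bX)=\sum_{i=1}^m a_i\big(H(\bX+t_i\bX)-H(\bX)\big)\qquad\text{and}\qquad\Psi(\bX)=\Phi(\bX)-H(\bX).\]
Each term of $\Phi$ is non-negative. Put $Q=2^{a_1+\cdots+a_m}$ and $\epsilon=Q^{-3}$. By hypothesis some $a_i$ is positive, and $\delta\gg\log\Lambda\geq1$.

\medskip
\noindent\emph{An extremal variable.}
Consider all $\bX=(X,W)$ with $X$ uniform on $A$. For these $\Psi(\bX)\geq-\log\abs{A}$, and if $W$ is constant then $\Psi(\bX)\leq\delta-\log\abs{A}$. Fix such an $\bX$ for which $\Psi(\bX)$ is at most $\delta-\log\abs{A}$ and is within $\epsilon$ of the infimum. Since $\Phi(\bX)\geq0$ and $H(\bX)\leq\log\abs{A}$,
\begin{equation}\label{eq-ext}
\Phi(\bX)\leq\delta\qquad\text{and}\qquad H(\bX)\geq\log\abs{A}-\delta.
\end{equation}

We claim that for every $\bY=(Y,V)$ and every $c\neq0$
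\begin{equation}\label{eq-pet}
\Psi(\bY+c\bX)\leq\Psi(\bY)+\epsilon.
\end{equation}
Write $Z=Y+cX$, $\bZ=\bY+c\bX$ and $\bX^*=(X,(V,W,Z))$. The chain rule gives
\[H(\bZ)+H(\bX^*)=H(\bX)+H(\bY).\]
Let primes denote an independent copy of all the variables, and condition everything on $V,W,V',W'$. Then, for each $i$,
\begin{align*}
H(X+t_iX')+H(Y+t_iY')&=H(Z+t_iZ',\,X+t_iX')\\
&\geq H(Z+t_iZ')+H(X+t_iX'\mid Z,Z').
\end{align*}
It follows that $\Psi(\bZ)+\Psi(\bX^*)\leq\Psi(\bX)+\Psi(\bY)$. The choice of $\bX$ ensures that $\Psi(\bX^*)\geq\Psi(\bX)-\epsilon$, which proves \eqref{eq-pet}.

\medskip
\noindent\emph{Slow growth.}
Suppose that $\bY=\bX+c_1\bX+c_2\bX+\cdots$ has at most $Q^3$ summands. Repeated use of \eqref{eq-pet} gives $\Psi(\bY)\leq\Psi(\bX)+1$. By \eqref{eq-ext} we deduce that $\Phi(\bY)\leq G(\bY)$, where
\[G(\bY)=H(\bY)-H(\bX)+\delta+1.\]
Therefore, whenever $a_i\geq1$,
\[G(\bY+t_i\bY)\leq G(\bY)+\Phi(\bY)/a_i\leq(1+1/a_i)G(\bY).\]
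Start from $\bX$, and for each $i$ apply the operation $\bY\mapsto\bY+t_i\bY$ exactly $3a_i$ times. Dilate the result by $t_1^{-a_1}\cdots t_m^{-a_m}$, and call it $\bY$ from now on. It has $Q^3$ summands, and
\begin{equation}\label{eq-slow}
H(\bY)-H(\bX)\leq e^{3m}(\delta+1)\ll\delta.
\end{equation}

For $\alpha\in I$ the summand $t^\alpha\bX$ occurs $\prod_i\binom{3a_i}{a_i+\alpha_i}\geq Q$ times in $\bY$. Remove $Q$ of these occurrences. What remains has entropy at least $H(\bX)$. As we put them back, the successive increases in entropy are non-increasing, by the submodularity inequality
\[H(U_1+U_2+U_3)-H(U_1+U_2)\leq H(U_1+U_3)-H(U_1)\]
for independent variables. Hence
\begin{equation}\label{eq-inv}
H(\bY+t^\alpha\bX)-H(\bY)\ll\delta/Q\qquad\text{for all }\alpha\in I.
\end{equation}

We now remove the conditioning. Write $\bY=(Y,V)$, sample values $v$ of $V$ and $w$ of $W$ independently, and let $Y_v$ and $X_w$ be independent variables with the corresponding conditional distributions. The three quantities
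\[\log\abs{A}-H(X_w),\qquad\max\big(0,H(Y_v)-\log\abs{A}\big),\qquad\sum_{\alpha\in I}\big(H(Y_v+t^\alpha X_w)-H(Y_v)\big)\]
are non-negative. The first has mean at most $\delta$ by \eqref{eq-ext}, and the third has mean $O(\abs{I}\delta/Q)$ by \eqref{eq-inv}. The second is at most $H(Y_v)-H(X_{w_1})$, where $w_1$ is the component of $v$ belonging to the first summand, so it has mean $O(\delta)$ by \eqref{eq-slow}. By Markov's inequality we can fix $v$ and $w$ such that, writing now $X=X_w$ and $Y=Y_v$,
\[H(X)\geq\log\abs{A}-O(\delta),\qquad H(Y)\leq\log\abs{A}+O(\delta),\]
and
\[\sum_{\alpha\in I}\big(H(Y+t^\alpha X)-H(Y)\big)\ll\abs{I}\delta/Q.\]

\medskip
\noindent\emph{Almost periods.}
The difference $H(Y+t^\alpha X)-H(Y)$ is the mean, over $x$ sampled from $X$, of the relative entropy $D_{\mathrm{KL}}(Y+t^\alpha x\,\|\,Y+t^\alpha X)$. By Markov's inequality there is $A'\subseteq A$ with $\bbp(X\notin A')\leq1/\Lambda$ on which all these relative entropies are $O(\Lambda\abs{I}\delta/Q)$. Since
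\[H(X)\leq\log2+\log\abs{A'}+\Lambda^{-1}\log\abs{A},\]
we have $\abs{A'}\geq e^{-O(\delta)}\abs{A}$.

Let $\tau(z)$ be the total variation distance between $Y+z$ and $Y$. This function is even and subadditive. Pinsker's inequality shows that $\tau(t^\alpha x)\ll(\Lambda\abs{I}\delta/Q)^{1/2}$ for $x\in T$ and $\alpha\in I$. Every $z\in(N+1)S$ is a sum of $O(N\abs{I})$ such elements. As $\abs{I}\ll\Lambda^m$ and $H(Y)\ll\Lambda$, a large enough choice of $C_0$ gives
\[\tau(z)\leq\eta:=\frac{1}{2(H(Y)+1)}\qquad\text{for all }z\in(N+1)S.\]
Let $\Omega=\{y:\bbp(Y=y)\geq e^{-H(Y)-1}\}$. Markov's inequality gives $\bbp(Y\in\Omega)\geq2\eta$, and so
\[\eta\,\abs{(N+1)S}\leq\sum_{z\in M}\bbp(Y+z\in\Omega)=\abs{\Omega}\leq e^{H(Y)+1}.\]
Since $1/\eta\ll\Lambda\leq e^{O(\delta)}$, this proves that $\abs{(N+1)S}\leq e^{O(\delta)}\abs{A}$.

Finally, taking any $i$ with $a_i\geq1$, we have $\abs{A+A'}\leq K_i^2\abs{A}\leq e^{O(\delta)}\abs{A'}$. By Ruzsa's covering lemma $A$ is covered by $e^{O(\delta)}$ translates of $T\subseteq S$. Hence $\abs{A+NS}\leq e^{O(\delta)}\abs{A}$. \qed

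\section{Proof of Theorem~\ref{th-prog}}\label{s-prog}

We first check that our models have small sumsets. A progression is a Bohr progression with no conditions, so the next lemma covers both.

\begin{lemma}\label{l-cells}
Let $B$ be a Bohr progression of rank $\rho$. Then $B$ is a union of $e^{O(\rho)}$ sets $C$ with $C-C\subseteq B$. Moreover, for $\lambda\in\{1,t_1,\ldots,t_m\}$, the set $B+\lambda\cdot B$ is covered by $e^{O(\rho)}$ translates of $B$.
\end{lemma}

\begin{proof}
Let $F\subset R^d$ be the set of admissible coefficient vectors. We will find $F'$ with $F'+F'\subseteq F$, and a partition of $F$ into $e^{O(\rho)}$ cells, such that $\lambda(f-f')\in F'$ for every $\lambda$ whenever $f$ and $f'$ share a cell. Both assertions follow from this. It is enough to partition according to each factor $[n]$ and each condition $(\chi,w)$ separately, and then take the common refinement.

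In characteristic $p$ take $F'=F$. For a factor $[n]$, record the $O(n^{m-1})$ coefficients of the monomials in which some exponent is $n-1$. For a condition $(\chi,w)$, record the $O(w^{m-1})$ values $\chi(t^\alpha f)$ with $\alpha\in I_{w+1}\setminus I_w$. Each record has at most $p$ possible values.

In characteristic zero define $F'$ by halving both the bound $2^n-1$ on the coefficients and the bound $1/10$. Here a monomial means one in $t_1,\ldots,t_{m-1}$. For a factor $[n]$, record each of the $n^{m-1}$ coefficients to within $(2^n-1)/4$. Also record exactly the $O(n^{m-2})$ coefficients of the monomials in which some exponent is $n-1$. This gives $\exp(O(n^{m-1}))$ cells.

For a condition $(\chi,w)$, let $\mathcal{M}_w$ be the set of monomials with all exponents less than $w$. The condition is equivalent to
\[\sum_{\mu\in\mathcal{M}_w}\norm{\chi(\mu f)}\leq\theta:=\frac{1}{10(2^w-1)}.\]
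This inequality clearly implies the condition. Conversely, choose signs so that each $\chi(\pm\mu f)$ is represented in $[0,1/10]$, and build up $g\in[w]$ one signed monomial at a time. The running sum of the representatives cannot leave $[0,1/10]$ without landing in $(1/10,1/5]$, which the condition forbids.

So $(\chi(\mu f))_{\mu\in\mathcal{M}_w}$ lies in an $\ell^1$ ball of radius $\theta$ and dimension $w^{m-1}$. Divide this ball into $\exp(O(w^{m-1}))$ parts of diameter at most $\theta/4$. For each of the $O(w^{m-2})$ monomials $\mu\in\mathcal{M}_{w+1}\setminus\mathcal{M}_w$, also record $\chi(\mu f)$ to within $\theta/(4w^{m-1})$. This gives $\exp(O(w^{m-1}))$ cells in all, and within a cell $\sum_{\mu\in\mathcal{M}_w}\norm{\chi(\mu\lambda(f-f'))}\leq\theta/2$, as required.
\end{proof}

The progression will be assembled one summand at a time, using the following lemma.

\begin{lemma}\label{l-add}
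Let $b\geq2$, and let $U,T\subset M$ be finite non-empty sets with $2^{b^m}\abs{U}\leq\abs{T}$. Then there is $x\in T$ such that $\abs{U+[b]\cdot x}\geq2^{b^m/2}\abs{U}$.
\end{lemma}

\begin{proof}
Let $D=D(I_b)$, and count the solutions of $u+gx=u'+g'x$ with $u,u'\in U$ and $g,g'\in D$. There are $\abs{U}\abs{D}$ with $g=g'$. A quadruple with $g\neq g'$ is a solution for at most one $x$. Hence some $x\in T$ has at most
\[\abs{U}\abs{D}+\abs{U}^2\abs{D}^2/\abs{T}\leq2\abs{U}\abs{D}\]
solutions. By the Cauchy--Schwarz inequality, $\abs{U+D\cdot x}\geq\abs{U}\abs{D}/2$.
\end{proof}

In this section and the next we write $k=\log K$ and $L=\log\abs{A}$. By Theorem~\ref{th-size},
\begin{equation}\label{eq-size}
L\ll k^{m/(m-1)}\ll k^2.
\end{equation}
If $K$ is bounded then so is $\abs{A}$, and the model $\{0\}$ suffices in both inverse theorems. We therefore assume that $k$ is large, and we put $N=\lceil k^5\rceil$.

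\begin{proof}[Proof of the upper bound in Theorem~\ref{th-prog}]
Let $a=\lceil k^{1/(2m-1)}\rceil$ and $\delta=ak$, so that $a^m\ll\delta$. We must show that $s=O(\delta)$ is possible, and so we may assume that $L>\delta$. Apply Proposition~\ref{p-main} with every $a_i=a$ to obtain $A'$, $T$ and $S$. For $h\geq1$ let
\[T_h=\{x:t^{a\beta}x\in T\text{ for all }\beta\in I_h\}.\]
The cube $I_{ha}$ is tiled by the sets $a\beta+I_a$, so $[ha]\cdot x\subseteq h^mS$ for all $x\in T_h$. We claim that
\begin{equation}\label{eq-int}
\abs{T_h}\geq e^{-O(h^m\delta)}\abs{A}.
\end{equation}

Start with $C=A'$, and take the non-zero $\beta\in I_h$ in increasing order of coordinate sum. We shrink $C$ so that $t^{a\beta}\cdot(C-C)\subseteq T$ for each $\beta$ in turn. When we reach $\beta$, this is already known for some $\beta-e_i$. Hence $t^{a\beta}\cdot C$ lies in a translate of $t_i^a\cdot T\subseteq S$. By \eqref{eq-avg}, a proportion at least $\abs{A'}/\abs{S-A'}\geq e^{-O(\delta)}$ of it lies in one translate of $A'$, and we keep only the corresponding part of $C$. At the end $C-C\subseteq T_h$, which proves \eqref{eq-int}.

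Let $h_0$ be the least power of $2$ with $h_0^m\delta\geq L$. Begin with $P=\{0\}$ and run through the stages $h=h_0,h_0/2,\ldots,1$. At stage $h$, as long as $2^{(ha)^m}\abs{P}\leq\abs{T_h}$, use Lemma~\ref{l-add} to replace $P$ by $P+[ha]\cdot x$ with $x\in T_h$.

By \eqref{eq-int}, at the end of stage $h$ we have $\abs{P}\geq e^{-O(h^m\delta)}\abs{A}$. A bound of the same form holds at the start of the stage, either by the previous stage or by the choice of $h_0$. As $\abs{T_h}\leq\abs{S}\leq e^{O(\delta)}\abs{A}$, the number of steps in stage $h$ is
\[O\big(h^m\delta/(ha)^m\big)=O(\delta/a^m).\]
The stage therefore adds $O(kh^{m-1})$ to the rank. By \eqref{eq-size} and the inequality $k\leq a^{2m-1}$, the final rank is
\[\ll kh_0^{m-1}\ll k(L/\delta)^{(m-1)/m}\ll k\cdot k^{1/m}a^{-(m-1)/m}\leq\delta.\]

The final progression has $\abs{P}\geq e^{-O(\delta)}\abs{A}$. It lies in a sum of $O(h_0^m\delta)=O(L)$ copies of $S$, and hence in $NS$. So $\abs{P}\leq\abs{A+P}\leq e^{O(\delta)}\abs{A}$. By Ruzsa's covering lemma $A$ is covered by $e^{O(\delta)}$ translates of $P-P=P+P$, and by Lemma~\ref{l-cells} it is covered by $e^{O(\delta)}$ translates of $P$.
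\end{proof}

The optimality of this bound is proved in Section~\ref{s-lower}.

\section{Proof of Theorem~\ref{th-bohr}}\label{s-bohr}

The loss in the previous section arose because every summand, however large, had to fit inside the one set $NS$. We now use a different $S$ at each scale. The large summands are allowed to overshoot, and the excess is cut away by Bohr conditions at the smaller scales.

Let $\widehat M$ be the compact group of characters $\chi:M\to\bbr/\bbz$, with Haar probability measure $\mu$. We write $e(\theta)=e^{2\pi i\theta}$ and $\widehat U(\chi)=\bbe_{u\in U}e(\chi(u))$, so that $\int\abs{\widehat U}^2\,d\mu=1/\abs{U}$. For non-zero $g\in R$ the map $\chi\mapsto\chi(g\,\cdot)$ is an automorphism of $\widehat M$, and so preserves $\mu$.

The first lemma supplies many characters which are small on $S$. It is a standard argument on the large spectrum of a slowly growing set; compare \cite{Sa13}.

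\begin{lemma}\label{l-spec}
Let $S\subset M$ be a finite set containing $0$, with $\abs{NS}\leq e^\Delta\abs{S}$, where $\Delta\geq1$ and $N\geq100\Delta^2$. Then the set
\[\Gamma=\{\chi\in\widehat M:\norm{\chi(z)}\leq1/10\text{ for all }z\in S\}\]
satisfies $\mu(\Gamma)\geq1/(2\abs{NS})$.
\end{lemma}

\begin{proof}
Since $1.1^{11}>e$, there is $1\leq j\leq12\Delta$ such that $U=jS$ satisfies $\abs{U+S}\leq1.1\abs{U}$. For $z\in S$ it follows that $\abs{1-e(\chi(z))}\,\abs{\widehat U(\chi)}\leq1/5$. As $\abs{1-e(\theta)}\geq4\norm{\theta}$, we have $\abs{\widehat U(\chi)}\leq1/2$ outside $\Gamma$. Put $h=\lceil\Delta\rceil+2$, so that $hU\subseteq NS$. By Parseval's identity and the Cauchy--Schwarz inequality,
\[\frac{1}{\abs{NS}}\leq\int\abs{\widehat U}^{2h}\,d\mu\leq\mu(\Gamma)+\frac{4^{1-h}}{\abs{U}}\leq\mu(\Gamma)+\frac{1}{2\abs{NS}}.\qedhere\]
\end{proof}

The second is dual to Lemma~\ref{l-add}.

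\begin{lemma}\label{l-cut}
Let $b\geq2$, let $U\subset M$ be finite, and let $\Gamma\subseteq\widehat M$ be a closed set with $\mu(\Gamma)\abs{U}\geq4^{b^m}$. Then there is $\chi\in\Gamma$ such that at most $2^{-b^m/2}\abs{U}$ elements $u\in U$ satisfy
\begin{equation}\label{eq-cond}
\norm{\chi(gu)}\leq1/10\qquad\text{for all }g\in[b].
\end{equation}
\end{lemma}

\begin{proof}
Let $D=D(I_b)$. Since $\cos^2(\pi/5)>1/2$, the indicator of \eqref{eq-cond} is at most
\begin{equation}\label{eq-fej}
2\,\big\lvert\bbe_{g\in D}\,e(\chi(gu))\big\rvert^2.
\end{equation}
Expand the square and average over $u\in U$ and $\chi\in\Gamma$. The pairs $g=g'$ contribute $2^{-b^m}$. For $g\neq g'$, the Cauchy--Schwarz inequality and the invariance of $\mu$ give
\[\bbe_{\chi\in\Gamma}\big\lvert\bbe_{u\in U}\,e(\chi((g-g')u))\big\rvert\leq(\mu(\Gamma)\abs{U})^{-1/2}\leq2^{-b^m}.\]
The average of \eqref{eq-fej} is thus at most $4\cdot2^{-b^m}\leq2^{-b^m/2}$.
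\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-bohr}]
We use two large constants, choosing first $C$ and then $C_1$. The constants in $O(\cdot)$ depend on neither, while those in $O_C(\cdot)$ may depend on $C$. Put $b_j=2^j\lceil C_1\log k\rceil$, and let $J\geq0$ be least with $b_Jk\geq L$. By \eqref{eq-size}, $J\ll\log k$.

For $j=J,J-1,\ldots,0$ we construct a Bohr progression $B_j$ such that
\begin{equation}\label{eq-ind}
\abs{B_j}\leq e^{Cb_jk}\abs{A}\qquad\text{and}\qquad\max_x\,\abs{B_j\cap(A+x)}\geq e^{-Cb_jk}\abs{A}.
\end{equation}
Each step will add $O_C(k)$ to the rank. We start with $B_J=\{0\}$.

Suppose that $B_{j+1}$ has been constructed, and write $b=b_j$ and $\delta=bk$. Since $\delta<L$, \eqref{eq-size} gives $b^{m-1}\ll k$, that is, $b^m\ll\delta$. If $C_1$ is large then Proposition~\ref{p-main} applies with every $a_i=b$, and provides $A'$, $T$ and $S$.

\medskip
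\noindent\emph{Adding.}
Choose $U=B_{j+1}\cap(A+x)$ of size at least $e^{-2C\delta}\abs{A}$. As long as $2^{b^m}\abs{U}\leq\abs{T}$, use Lemma~\ref{l-add} to replace $U$ by $U+[b]\cdot y$ with $y\in T$. This takes $O_C(\delta/b^m)$ steps, which is fewer than $N$. At the end
\[\abs{U}\geq e^{-O(\delta)}\abs{A}\qquad\text{and}\qquad U\subseteq x+A+(N-1)S.\]
Note that this lower bound no longer involves $C$. Add the same summands to $B_{j+1}$, letting the old characters ignore the new coordinates. This gives a Bohr progression $B\supseteq U$ with $\abs{B}\leq e^{O_C(\delta)}\abs{A}$, and adds $O_C(\delta/b)=O_C(k)$ to the rank.

The rank of $B$ is $O_C(k\log k)$, which is at most $\delta$ if $C_1$ is large in terms of $C$. Since $\abs{U-A'}\leq\abs{A+NS}$, \eqref{eq-avg} shows that some translate of $A'$ contains $e^{-O(\delta)}\abs{A}$ elements of $U$. By Lemma~\ref{l-cells}, a proportion $e^{-O(\delta)}$ of these have all their differences in $B$. Those differences also lie in $T$, so
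\begin{equation}\label{eq-BT}
\abs{B\cap T}\geq e^{-O(\delta)}\abs{A}.
\end{equation}

\medskip
\noindent\emph{Cutting.}
We have $\abs{NS}\leq e^{O(\delta)}\abs{S}$ and $\delta\ll k^2$, so Lemma~\ref{l-spec} applies, and its set $\Gamma$ has $\mu(\Gamma)\geq e^{-O(\delta)}/\abs{A}$. As long as $\mu(\Gamma)\abs{B}\geq4^{b^m}$, take the character $\chi\in\Gamma$ given by Lemma~\ref{l-cut}, and discard the elements of $B$ which fail \eqref{eq-cond}. The result is again a Bohr progression, since we have imposed a condition of width $b$ with the character $f\mapsto\chi(\sum_i f_ix_i)$. The process takes $O_C(\delta/b^m)$ steps, and so adds $O_C(k)$ to the rank. Call the result $B_j$. Then
\[\abs{B_j}\leq4^{b^m}/\mu(\Gamma)\leq e^{O(\delta)}\abs{A}.\]

No element $u\in T$ is ever discarded, because $gu\in S$ for all $g\in[b]$. Hence \eqref{eq-BT} holds for $B_j$. As $\abs{T-A}\leq e^{O(\delta)}\abs{A}$, \eqref{eq-avg} shows that some translate of $A$ contains $e^{-O(\delta)}\abs{A}$ elements of $B_j$. Neither of the two bounds on $B_j$ involves $C$, so \eqref{eq-ind} holds if $C$ is large enough. This completes the induction.

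\medskip
Now regard $C$ and $C_1$ as fixed. The Bohr progression $B_0$ has rank $O(k\log k)$ and size at most $e^{O(k\log k)}\abs{A}$. A translate of it contains a set $A_0\subseteq A$ of size at least $e^{-O(k\log k)}\abs{A}$. Since $\abs{A+A_0}\leq K^2\abs{A}$, Ruzsa's covering lemma covers $A$ by $e^{O(k\log k)}$ translates of $A_0-A_0\subseteq B_0+B_0$. Lemma~\ref{l-cells} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th-lower}}\label{s-lower}

We first observe that a progression $P=\sum_i[n_i]\cdot x_i$ of rank $\rho$ is $O(\rho)$-regular. The doubling bound is in Lemma~\ref{l-cells}. For the rest take $P_j=\sum_i[n_i-j]\cdot x_i$, omitting the terms with $n_i\leq j$. This removes $O(j\rho)$ digits, so $P$ is covered by $e^{O(j\rho)}$ translates of $P_j$. Part (1) of Theorem~\ref{th-lower} therefore implies the optimality claimed in Theorem~\ref{th-prog}.

Both examples use the same parameters. For a large integer $\ell$ put
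\[a=\ell^{m-1},\qquad b=\ell^m,\qquad n=\ell^{2m-1},\qquad \sigma=\ell^{2m(m-1)}.\]
Then
\[\sigma=n^m/b=an^{m-1}=(n^{m-1})^{2m/(2m-1)}.\]
Each example will satisfy \eqref{eq-hyp} with $\log K\ll n^{m-1}$. Given a large $K$ we take the largest admissible $\ell$, so that $\sigma\gg(\log K)^{2m/(2m-1)}$. It then suffices to prove that $s\gg\sigma$ in part (1) and $s\gg\sigma/\log n$ in part (2).

\begin{proof}[Proof of (1)]
The example is a perforated cube of digits. Let
\[W=\{\alpha\in I_n:\text{each }\alpha_i\text{ is congruent modulo }b\text{ to an element of }\{b-a,\ldots,b-1\}\}.\]
This is a grid of holes of side $a$, with $\abs{W}=\sigma$. The sets $W-a\beta$ for $\beta\in I_\ell$ partition $I_n$. In each coordinate direction $W$ consists of $\sigma/a=n^{m-1}$ runs of length $a$.

Put $E=I_n\setminus W$, so that $\partial E\ll n^{m-1}$. Let $A=[E]$ in characteristic $p$, and $A=D(E)$ in characteristic zero. In the latter case the digits of a polynomial with non-negative coefficients are the binary digits of its coefficients. Allowing for carries, an element of $A+t_i\cdot A$ has its non-zero digits in $E+\{0,e_i\}+\{0,e_m\}$. Hence $A$ satisfies \eqref{eq-hyp} with $\log K\ll n^{m-1}$. Also $\log\abs{A}\gg n^m$.

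Suppose that an $s$-regular set $P$ $s$-controls $A$. Then $\abs{P}\geq e^{-s}\abs{A}$ and $\abs{A+P}\leq e^s\abs{P+P}\leq e^{3s}\abs{A}$. By \eqref{eq-avg}, some translate of $P_b$ contains a set $U\subseteq A$ with
\[\abs{U}\geq e^{-3s}\abs{P_b}\geq e^{-(b+4)s}\abs{A}.\]

Fix $\beta\in I_\ell$. As $a\beta\in I_b$, the set $t^{a\beta}\cdot U$ lies in a translate of $P$. By Ruzsa's covering lemma there is $X\subseteq t^{a\beta}\cdot U$ with $\abs{X}\leq e^{3s}$ such that every $y\in t^{a\beta}\cdot U$ satisfies
\[y+z=x+z'\qquad\text{for some }x\in X\text{ and }z,z'\in A.\]
The digits of $z$ and $z'$ vanish on $W$. In characteristic $p$, therefore, $y$ and $x$ agree on $W$. In characteristic zero, on each run of $W$ in the direction $e_m$, the $a$-digit numbers read from $y$ and $x$ differ by $0$ or $\pm1$ modulo $2^a$, since only a carry can enter the run. In either case the digits of $y$ on $W$ take at most $e^{3s}3^{n^{m-1}}$ values.

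This bounds the number of digit patterns of $U$ on $W-a\beta$. These $\ell^m=b$ sets partition $I_n$, and so
\[n^m\ll\log\abs{A}\leq(b+4)s+b(3s+2n^{m-1}).\]
Since $b=o(n)$, we conclude that $s\gg n^m/b=\sigma$.
\end{proof}

The perforated cube has small perimeter, so part (2) needs a different example. We replace the holes by random characters.

\begin{proof}[Proof of (2)]
Put $r=\sigma/a^m$, $q=\sigma/b^m$ and $J=\lfloor r/5\rfloor$. Both $r=\ell^{m(m-1)}$ and $q=\ell^{m(m-2)}$ are positive integers, and $qn^m=r\sigma$. Call $(u_1,\ldots,u_J)\in[n]^J$ \emph{special} if
\begin{itemize}
\item[(i)] the sums $\sum_jg_ju_j$ with $g_j\in D(I_a)$ are all distinct, and
\item[(ii)] there are $x_1,\ldots,x_q$ in some $M\supseteq R$, and a list of $\sigma$ elements $t^\alpha x_i$ with $\alpha\in I_\sigma$, such that every $u_j$ is a $\{-1,0,1\}$-combination of this list.
\end{itemize}
We will construct a Bohr progression which contains no special tuple, and then show that efficient control would force it to contain one.

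We first count the special tuples. There are $\exp(O(\sigma\log n))$ choices for the pairs $(\alpha,i)$ in (ii), and $3^{\sigma J}$ choices for the coefficients. These choices express the $u_j$ as $R$-linear forms in $x_1,\ldots,x_q$. The tuple is then determined by the values of a maximal linearly independent set of these forms, for which there are at most $\abs{[n]}^q=\exp(O(qn^m))$ possibilities. Thus there are $\exp(O(r\sigma))$ special tuples.

Let $C$ be a large integer constant, choose characters $\chi_1,\ldots,\chi_{Cr}$ of $R$ independently from Haar measure, and let
\[A=\{u\in[n]:\norm{\chi_i(gu)}\leq1/10\text{ for all }i\leq Cr\text{ and }g\in[a]\}.\]
By the majorant \eqref{eq-fej} and property (i), the probability that all entries of a given special tuple satisfy the condition for one random character is at most
\[2^J\,\bbe_\chi\prod_{j=1}^J\big\lvert\bbe_{g\in D(I_a)}\,e(\chi(gu_j))\big\rvert^2=2^{J-Ja^m}\leq2^{-\sigma/10}.\]
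If $C$ is large, a union bound lets us fix the characters so that $A^J$ contains no special tuple.

The set $A$ is a Bohr progression of rank $n^{m-1}+Cra^{m-1}\ll n^{m-1}$. By Lemma~\ref{l-cells} it satisfies \eqref{eq-hyp} with $\log K\ll n^{m-1}$. We also have $\log\abs{A}\gg n^m$. Indeed, for each character we can divide $D(I_n)$ into $\exp(O(a^m))$ classes within which all differences satisfy the condition. In characteristic $p$ we record $a^m$ values exactly, and in characteristic zero we record $a^{m-1}$ values to within $1/(10\cdot2^aa^{m-1})$. Hence $\abs{A}\geq2^{n^m}e^{-O(\sigma)}$.

Suppose now that $P=\sum_i[E_i]\cdot x_i$ $s$-controls $A$, where $\sum_i\partial E_i\leq s$ and $s=c\sigma/\log n$ for a small constant $c>0$. In characteristic $p$ the set $P$ is a group. In characteristic zero it is a sum of at most $s$ symmetric arithmetic progressions, one for each run of digits in the direction $e_m$. So $\abs{P+P}\leq e^{O(s)}\abs{P}$, and hence
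\begin{equation}\label{eq-PA}
\abs{P-A}\leq e^{O(s)}\abs{A}.
\end{equation}

Splitting each $E_i$ into its connected components in the grid does not change the total perimeter. A connected set has extent at most its perimeter in every direction. After absorbing monomials into the $x_i$ we may therefore assume that each $E_i\subseteq I_\sigma$.

By the Loomis--Whitney inequality, $\partial E\geq\abs{E}^{(m-1)/m}$. In particular $\sum_i\abs{E_i}\leq s^2$. The $E_i$ with fewer than $b^m$ elements have total size at most $bs=o(n^m)$, and there are at most $s/b^{m-1}$ others. If $P'$ is the sum of $[E_i]\cdot x_i$ over these others, then $\log\abs{P'}\gg n^m$.

Among the elements $t^\alpha x_i$ with $\alpha\in E_i$ which occur in $P'$, choose a maximal family $\mathcal{L}$ whose subset sums are distinct. Each of the remaining elements is a $\{-1,0,1\}$-combination of $\mathcal{L}$. Every element of $P'$ is thus an integer combination of $\mathcal{L}$ with coefficients $O(s^2)$, which gives $\abs{\mathcal{L}}\gg n^m/\log n$. In particular $\abs{\mathcal{L}}\geq\sigma$. The average number of members of $\mathcal{L}$ per generator $x_i$ of $P'$ is
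\[\gg\frac{n^mb^{m-1}}{s\log n}=\frac{b^m}{c},\]
and so is at least $b^m$ if $c$ is small. Taking the $q$ most used generators, or all of them if there are fewer, we find $\sigma=qb^m$ members of $\mathcal{L}$ which involve at most $q$ generators.

Their $2^\sigma$ subset sums are distinct elements of $P$. By \eqref{eq-avg} and \eqref{eq-PA}, a proportion $e^{-O(s)}$ of them lie in one translate of $A$. By Lemma~\ref{l-cells}, a proportion $\exp(-O(n^{m-1}))$ of those have all their differences in $A$. Hence $A$ contains at least $2^{\sigma/2}$ elements which are $\{-1,0,1\}$-combinations of our $\sigma$ members of $\mathcal{L}$.

Choose $u_1,\ldots,u_J$ from these elements one at a time, maintaining (i). At the $j$th step at most $4^{ja^m}\leq2^{2\sigma/5}$ choices are forbidden, so this is possible. We have found a special tuple in $A^J$, which is a contradiction.
\end{proof}

\section{Transcendental dilates}\label{s-dil}

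Let $A\subset\bbr$ be finite and let $\xi$ be transcendental. Konyagin and {\L}aba \cite{KL} showed that $\abs{A+\xi\cdot A}/\abs{A}$ tends to infinity with $\abs{A}$. Sanders \cite{Sa08,Sa12} improved their bound using inverse theorems for $A+A$. Conlon and Lim \cite{CL1} then used compressions to reach the lower bound $\exp(c\sqrt{\log\abs{A}})$, which is sharp apart from the value of $c$.

Bloom \cite{Bl} proved a two-parameter analogue in characteristic $p$, which corresponds to the case $R=\bbf_p[t_1,t_2]$ of Theorem~\ref{th-size}. He conjectured the following statement for the real numbers.

\begin{corollary}\label{cor-bloom}
Let $\xi\in\bbr$ be transcendental and $K_1,K_2\geq2$. Every finite $A\subset\bbr$ with $\abs{A+A}\leq K_1\abs{A}$ and $\abs{A+\xi\cdot A}\leq K_2\abs{A}$ satisfies
\[\log\abs{A}\ll(\log K_1)(\log K_2).\]
\end{corollary}

Since $\abs{A+2\cdot A}\leq K_1^3\abs{A}$, this follows from Theorem~\ref{th-size} with $R=\bbz[\xi]$. To prove that theorem we show that the set $2S$ in Proposition~\ref{p-main} is larger than $A'$ by a factor of $2$ for all but one of the monomials in the box.

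\begin{proof}[Proof of Theorem~\ref{th-size}]
Write $L=\log\abs{A}$ and $k_i=\log K_i$. We may assume that $L$ is large and that $k_1\cdots k_m\leq L^{m-1}$, so that some $k_i\leq L^{1-1/m}$. Let $c>0$ be a small constant, and put $a_i=\lfloor cL/k_i\rfloor$ and $a=(a_1,\ldots,a_m)$. Then $\delta\leq mcL$ and $\sum_ia_i\geq cL^{1/m}-1$, so Proposition~\ref{p-main} applies with $N=2$. If $c$ is small enough then $\abs{A'}\geq2$.

Order $\bbz^m$ lexicographically, and define $v(g)\in\bbz^m$ for non-zero $g\in R$ as follows. In characteristic $p$ it is the least exponent occurring in $g$. In characteristic zero it is the least exponent of $(t_1,\ldots,t_{m-1})$ occurring in $g$, followed by the $2$-adic valuation of the corresponding coefficient. Then $v(gg')=v(g)+v(g')$, so $v$ extends to the fraction field. Fix a basis of $M$, and for $x\neq0$ let $v(x)$ be the least value of $v$ on the non-zero coordinates of $x$. Thus $v(gx)=v(g)+v(x)$.

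Choose a non-zero $y\in T=A'-A'$ with $v(y)$ minimal, and let $D=D(I\setminus\{a\})$. Any non-zero $g\in D-D$ has $v(g)\in I\setminus\{a\}$, so $v(g)<a$. Therefore, for every non-zero $x\in T$,
\[v(gy)<a+v(y)\leq v(t^ax).\]
It follows that all the sums in $t^a\cdot A'+D\cdot y$ are distinct. This set lies in a translate of $2S$, and so
\[2^{\abs{I}-1}\abs{A'}\leq\abs{2S}\leq e^{O(\delta)}\abs{A'}.\]
Hence $\abs{I}\ll L$. On the other hand $\abs{I}=\prod_i(a_i+1)\geq(cL)^m/(k_1\cdots k_m)$, and the theorem follows.
\end{proof}

We end with the question left open by Theorem~\ref{th-bohr}. Its proof spends $O(\log K)$ in rank at each of $O(\log\log K)$ scales, and we know of no example which provably needs them all. By Theorem~\ref{th-lower}, the following seems the natural form of the polynomial Freiman--Ruzsa problem in higher dimension.

\begin{question}
Is every set satisfying \eqref{eq-hyp} $O(\log K)$-controlled by a Bohr progression of rank $O(\log K)$?
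\end{question}

\begin{thebibliography}{99}

\bibitem{Bac} B. Bachner, \emph{Linear sofic representations of amenable algebras}, arXiv:2602.05039.

\bibitem{Bar} L. Bartholdi, \emph{On amenability of group algebras, II: graded algebras}, arXiv:math/0611709.

\bibitem{Bl} T. F. Bloom, \emph{A polynomial Freiman-Ruzsa inverse theorem for function fields}, Discrete Anal. (2025), Paper No. 24.

\bibitem{CL1} D. Conlon and J. Lim, \emph{Sums of transcendental dilates}, Bull. Lond. Math. Soc. \textbf{55} (2023), 2400--2406.

\bibitem{CL2} D. Conlon and J. Lim, \emph{Sums of algebraic dilates}, arXiv:2508.18586.

\bibitem{GGMT1} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

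\bibitem{GMT} B. Green, F. Manners, and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem{GS} B. Green and T. Sanders, \emph{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. (2) \textbf{168} (2008), 1025--1054.

\bibitem{KL} S. Konyagin and I. {\L}aba, \emph{Distance sets of well-distributed planar sets for polygonal norms}, Israel J. Math. \textbf{152} (2006), 157--179.

\bibitem{LR} S. Lovett and O. Regev, \emph{A counterexample to a strong variant of the polynomial Freiman-Ruzsa conjecture in Euclidean space}, Discrete Anal. (2017), Paper No. 8.

\bibitem{Pe} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

\bibitem{Ra} R. Raghavan, \emph{Improved bounds for the Freiman-Ruzsa theorem}, arXiv:2512.11217.

\bibitem{Sa08} T. Sanders, \emph{Appendix to `Roth's theorem on progressions revisited' by J. Bourgain}, J. Anal. Math. \textbf{104} (2008), 193--206.

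\bibitem{Sa12} T. Sanders, \emph{On the Bogolyubov-Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{Sa13} T. Sanders, \emph{The structure theory of set addition revisited}, Bull. Amer. Math. Soc. \textbf{50} (2013), 93--127.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
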